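# Tensor scaling at the optimal rate and the hardness of the null-cone problem

Claude

*Autonomous unpublished manuscript*

## Abstract

Tensor scaling asks for local changes of basis that bring the marginals of a tensor within squared distance $\varepsilon$ of uniform. Bürgisser, Garg, Oliveira, Walter and Wigderson solved this problem in time $\mathrm{poly}(n,b,1/\varepsilon)$ for tensors with $n$ entries of $b$ bits, using order $1/\varepsilon$ iterations. They asked whether the dependence on $1/\varepsilon$ can be made polylogarithmic.

We determine this dependence. We give a deterministic algorithm that uses $\mathrm{poly}(n)\cdot\widetilde O(b/\sqrt\varepsilon)$ bit operations in total, and we construct small tensors for which every solution takes $\widetilde\Omega(b/\sqrt\varepsilon)$ bits to write down. A randomized version of the algorithm reaches arbitrary prescribed marginals at the same rate in $\varepsilon$.

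The length of the output is not the only obstacle. We prove that the underlying decision problem, null-cone membership, is at least as hard as identity testing for general arithmetic circuits. Even placing it in NP would therefore imply new circuit lower bounds.

## 1 Introduction and summary of results

Scaling algorithms improve an object by repeated small changes of basis until it is nearly balanced. Their speed matters because the accuracy they reach determines which algebraic questions they can decide. This paper studies how fast tensors can be balanced.

We use the setting of [BGOWW17]. The group $G=\mathrm{SL}(n_1)\times\dots\times\mathrm{SL}(n_d)$ acts on the last $d$ factors of
$$V=\mathbb C^{n_0}\otimes\mathbb C^{n_1}\otimes\dots\otimes\mathbb C^{n_d}.$$
Put $n=n_0n_1\cdots n_d$ and assume $n_i\ge2$ for $i\geq 1$. If $M_i$ is the flattening of a tensor $Y\ne0$ into a matrix with $n_i$ rows, its $i$-th *marginal* is $\rho_i(Y)=M_iM_i^\dagger/\|Y\|^2$. The distance from balance is
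$$\mathrm{ds}(Y)=\sum_{i=1}^d\|\rho_i(Y)-I/n_i\|_F^2 .$$
A tensor $X$ lies in the *null cone* if $\inf_{g\in G}\|g\cdot X\|=0$. By the Kempf–Ness theorem, a nonzero $X$ lies outside the null cone exactly when $\mathrm{ds}$ takes arbitrarily small values on $G\cdot X$. These notions capture the common zeros of invariant polynomials, entanglement distillation, and the asymptotic slice rank; see [BGOWW17].

The main theorem of [BGOWW17] takes an integer tensor $X$ with $b$-bit entries. In time $\mathrm{poly}(n,b,1/\varepsilon)$, it either recognizes that $X$ is in the null cone or finds $Y\in G\cdot X$ with $\mathrm{ds}(Y)<\varepsilon$. The first open problem of that paper asks for time $\mathrm{poly}(n,b,\log(1/\varepsilon))$, and for a polynomial-time null-cone test.

### 1.1 Earlier work

We state all rates in terms of the squared error $\varepsilon$.

- **First-order methods.** The algorithm of [BGOWW17] takes $O\big(d(b+\log n)/(\varepsilon\min_{i\ge1} n_i)\big)$ iterations when $\varepsilon\le d/\max_{i\ge1} n_i^2$. It has been extended to prescribed marginals [BFG+18], to general representations [BFG+19], and to convex optimization over moment polytopes [DSW26]. For our problem, all of these give order $1/\varepsilon$ iterations.

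- **Second-order methods.** For $d=2$, polylogarithmic dependence on $1/\varepsilon$ is possible [AGLOW18]. For larger $d$, the trust-region method of [BFG+19] and the interior-point method of [HNW23] have iteration counts that grow with the radius of the search region; see [CNW26] for an obstruction to better barriers. Taking a radius of order $1/\sqrt\varepsilon$ suggests about $1/\sqrt\varepsilon$ iterations in exact arithmetic. The iterates can then have about $1/\sqrt\varepsilon$ bits, so updating them at every iteration still costs order $1/\varepsilon$.

- **Barriers.** Franks and Reichenbach [FR21] showed that for $d=3$, near-minimizers of $\|g\cdot X\|$ can be exponentially far from the identity. They also showed that tensors in the null cone can be exponentially close to balanced. These results constrain particular methods, and null-cone membership has still been expected to lie in P. Makam and Wigderson [MW21] showed that the variety underlying symbolic determinant identity testing is not a null cone. That statement concerns varieties and does not exclude reductions.

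### 1.2 Our results

**Technical results.** The notation $\widetilde O$ hides factors polynomial in $\log(nb/\varepsilon)$.

**Theorem 1.1 (Main theorem).** *There is a deterministic algorithm with the following guarantee. Given $\varepsilon\in(0,1]$ and an integer tensor $X$ with entries of absolute value at most $2^b$, it either correctly reports that $X$ is in the null cone, or outputs a rational $g\in G$ and $Y=g\cdot X$ with $\mathrm{ds}(Y)<\varepsilon$. It uses*
$$O\Big(\frac{\sqrt d\,(b+\log n)}{\sqrt\varepsilon}\Big)\ \text{iterations}\qquad\text{and}\qquad \mathrm{poly}(n)\cdot\widetilde O\Big(\frac b{\sqrt\varepsilon}\Big)\ \text{bit operations in total.}$$

Up to a constant, this iteration bound is at most that of [BGOWW17] throughout the range of $\varepsilon$ considered there. Each of our iterations solves a linear system, and we do not optimize the factor $\mathrm{poly}(n)$.

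The same algorithm improves the dependence on $\varepsilon$ in [BFG+18]. Let $\Delta(X)$ be the *moment polytope* of $X$. It consists of the tuples of decreasingly ordered marginal spectra of the nonzero tensors in the closure of $\mathbb C\, G\cdot X$.

**Theorem 1.2 (Prescribed marginals).** *Given in addition a tuple $p=(p_1,\dots,p_d)\in\Delta(X)$ with $b$-bit rational entries, a randomized algorithm finds, with probability at least $1/2$, a tuple $g$ of invertible matrices with*
$$\sum_i\|\rho_i(g\cdot X)-\mathrm{diag}(p_i)\|_F^2<\varepsilon .$$
*It uses $\mathrm{poly}(n,b)\cdot\widetilde O(1/\sqrt\varepsilon)$ bit operations.*

The dependence on both $b$ and $\varepsilon$ in Theorem 1.1 is optimal up to logarithmic factors.

**Theorem 1.3 (Optimality).** *Let $m\ge1$ and $b\ge2\log_2(2m+1)+6$ be integers, and put $\sqrt\varepsilon=2^{-m}/(48m+24)$. There is a tensor $X$ outside the null cone, with $d=3$, $n=O(m^5)$ and entries in $\{0,1,2^b\}$, that has the following property. Every $Y=g\cdot X$ with $\mathrm{ds}(Y)\le\varepsilon$ has two nonzero entries whose absolute values have ratio at least $2^{b2^{m-2}}/\sqrt n$.*

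*Consequently, writing either $Y$ or $g$ as fractions of binary integers takes $\Omega\big(b/(\sqrt\varepsilon\log(1/\varepsilon))\big)$ bits.*

Here $n$ is polylogarithmic in $1/\varepsilon$. So no algorithm with such output runs in time $\mathrm{poly}(n,b)\,\varepsilon^{-c}$ for a constant $c<1/2$.

One might still hope for compressed output, or ask only for the decision. Our last result applies whatever the output format. *Arithmetic circuit identity testing* (ACIT) asks whether a division-free circuit over $\mathbb Z$ computes the zero polynomial.

**Theorem 1.4 (Hardness of the null cone).** *ACIT has a deterministic polynomial-time many-one reduction to null-cone membership, for $d=3$ and tensors with entries in $\{0,\pm1\}$.*

**Conceptual contributions.** The algorithm has two ingredients.

The first is a Newton step whose regularization is proportional to the gradient norm. This idea is due to Polyak [Pol09] in Euclidean space, and Doikov [Doi23] analyzed it for a class of functions that includes matrix scaling. We show that the extra error caused by noncommutativity is proportional to the gradient, and so is harmless.

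The second is a recursion on the precision, modeled on the fast Euclidean algorithm of Knuth and Schönhage [Sch71]. It makes the total cost nearly linear in the number of steps.

Both lower bounds come from one way of turning a computation into a tensor. It uses a chain along which mass is repeatedly halved, as do the constructions of Kravtsov [Kra07] and [FR21]. Adding one further slice that is forced to be tiny also has a precedent in [FR21]. The new feature is that the chain is coupled to an arbitrary circuit.

### 1.3 Plan of the paper

Section 2 introduces the objective function and recalls lower bounds on it. Section 3 presents and analyzes the algorithm. Section 4 encodes circuits as tensors and proves Theorem 1.4. Section 5 proves Theorem 1.3, and Section 6 lists open problems.

## 2 Tensor scaling as an optimization problem

In this section and the next, all tensors and matrices are real. Fix a *target* $p=(p_1,\dots,p_d)$, where each $p_i$ is a nonincreasing probability vector of length $n_i$. The *uniform* target has $p_{i,r}=1/n_i$.

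Let $\mathfrak s$ be the space of tuples $Z=(Z_1,\dots,Z_d)$ of symmetric traceless matrices, with inner product $\langle Z,W\rangle=\sum_i\operatorname{tr}Z_iW_i$. Such a tuple acts on $V$ by
$$\hat Z=\sum_i I\otimes\dots\otimes Z_i\otimes\dots\otimes I,\qquad \|\hat Z\|_{\rm op}\le\sqrt d\,\|Z\|.$$
Define
$$\mu(Y)=\big(\rho_i(Y)-\mathrm{diag}(p_i)\big)_{i=1}^d\in\mathfrak s .$$
Then $\|\mu(Y)\|^2\le2d$. For the uniform target, $\|\mu(Y)\|^2=\mathrm{ds}(Y)$.

Let $\mathcal B\subset G$ consist of the tuples of real lower triangular matrices with positive diagonal. For $g\in\mathcal B$ put
$$\chi(g)=\sum_{i,r}p_{i,r}\ln\big((g_i)_{rr}^2\big),\qquad f_X(g)=\ln\|g\cdot X\|^2-\chi(g).$$
We have $\chi(gg')=\chi(g)+\chi(g')$, and $\chi=0$ for the uniform target. Call $X$ *admissible* if $f_X\ge-2\ln n$ on $\mathcal B$. We use two known results to obtain admissible tensors.

**Fact 2.1** ([BGOWW17, Proposition 3.11]). *If an integer tensor $X$ is not in the null cone, then $\|g\cdot X\|^2\ge n^{-2}$ for all $g\in G$. In particular, $X$ is admissible for the uniform target.*

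**Fact 2.2** ([BFG+18, Section 2]). *There is a fixed polynomial $q$ with the following property. Suppose that $p\in\Delta(X)$ has $b$-bit rational entries. Then there is a homogeneous polynomial $P$ on $V$, with integer coefficients and degree $1\le D\le2^{q(n,b)}$, that does not vanish identically on $G\cdot X$ and satisfies*
$$|P(Y)|\le n^D\|Y\|^D,\qquad P(g\cdot Y)=e^{D\chi(g)/2}P(Y)\quad(g\in\mathcal B).$$

This combines the evaluation bound for highest weight vectors with the effective form of Mumford's theorem in that paper. We have reversed the order of each basis to obtain lower triangular matrices. As in [BFG+18], it follows that a random starting point is admissible.

**Lemma 2.3.** *Let $X$ be an integer tensor and $p$ as in Fact 2.2. Choose the entries of $A=(A_1,\dots,A_d)$ independently and uniformly from $\{1,\dots,M\}$, where $M=2(d2^{q(n,b)}+\sum_in_i)$. With probability at least $1/2$, all $A_i$ are invertible and $A\cdot X$ is admissible.*

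*Proof.* The polynomial $A\mapsto P(A\cdot X)\prod_i\det A_i$ is nonzero and has degree at most $M/2$. By the Schwartz–Zippel lemma, it is nonzero at $A$ with probability at least $1/2$. In that case $P(A\cdot X)$ is a nonzero integer. So for $g\in\mathcal B$,
$$1\le|P(A\cdot X)|\le e^{-D\chi(g)/2}\,n^D\|gA\cdot X\|^D .$$
Taking logarithms gives the claim. ∎

## 3 The Newton scaling algorithm

### 3.1 The algorithm

Put $N=\lceil\sqrt d\rceil$ for the uniform target and $N=\lceil\sqrt n\rceil$ otherwise. In both cases $N\ge\sqrt d$. For $Y\ne0$ and $y=Y/\|Y\|$, define an operator $H$ on $\mathfrak s$ by
$$\langle HZ,W\rangle=\langle\hat Zy,\hat Wy\rangle-\langle y,\hat Zy\rangle\langle y,\hat Wy\rangle+\sum_i\sum_{r<r'}(p_{i,r}-p_{i,r'})(Z_i)_{rr'}(W_i)_{rr'} .\tag{1}$$
It is positive semidefinite, and it is rational when $Y$ and $p$ are.

Suppose that $\mu=\mu(Y)\ne0$. Let $\lambda$ be the power of two in $[\,8N\|\mu\|,\,16N\|\mu\|\,)$. The *Newton step at $Y$* is the element $T\in\mathcal B$ determined by
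$$(H+\lambda)Z=-\mu,\qquad T_i^{\mathsf T}T_i=e^{Z_i}.\tag{2}$$

We compare tensors using
$$\mathrm{dist}(Y,Y')=\Big\|\frac{Y}{\|Y\|}-\frac{Y'}{\|Y'\|}\Big\|\le\frac{2\|Y-Y'\|}{\|Y\|}.$$
If $\kappa(g)$ is the condition number of $g$ as an operator on $V$, then
$$\mathrm{dist}(g\cdot Y,g\cdot Y')\le2\kappa(g)\,\mathrm{dist}(Y,Y').\tag{3}$$

The operation $\mathrm{Round}_s(Y)$ rescales $Y$ by a positive number so that its largest entry has absolute value $2^{s+1}n$, and then rounds every entry to an integer. The result has entries of $O(s+\log n)$ bits and is within distance $2^{-s}$ of $Y$.

> **Algorithm 1.**
>
> **Input:** A nonzero integer tensor $X$ with entries of absolute value at most $2^b$ (where $b\geq1$), a target $p$, and $\varepsilon\in(0,1]$.
>
> **Parameters:**
> - $\delta$ is the largest power of two with $2\delta\le\sqrt\varepsilon$.
> - $\eta=2^{-s}$ is the largest power of two with $\eta\le c\delta/(Nd)$, where $c$ is the constant of Lemma 3.3.
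> - $K=2^k$ is the least power of two with $K\ge400N(b+\log_2n)/\delta$.
> - $s_j=s+2^{j+2}$.
>
> **Procedure** $\mathrm{Run}(j,\tilde Y)$:
> 1. Replace $\tilde Y$ by $\mathrm{Round}_{s_j}(\tilde Y)$.
> 2. If $j=0$ and $\|\mu(\tilde Y)\|\le\delta$, abandon all open calls and go to **Finish**.
> 3. If $j=0$ and $\|\mu(\tilde Y)\|>\delta$, let $T$ be the Newton step at $\tilde Y$. Compute a rational $\tilde T\in\mathcal B$ with $\|\tilde T_i-T_i\|_F\le\eta$ for all $i$. Record $\tilde T$ and return it.
> 4. If $j>0$, compute $g=\mathrm{Run}(j-1,\tilde Y)$ and then $g'=\mathrm{Run}(j-1,g\cdot\tilde Y)$. Return $g'g$.
>
> **Main:** Call $\mathrm{Run}(k,X)$. If the call returns, report that $X$ is not admissible.
>
> **Finish:** Multiply the recorded steps $\tilde T^{(t)},\dots,\tilde T^{(1)}$ along a balanced binary tree. Output their product $g$ and $g\cdot X$.

**Theorem 3.1.** *Algorithm 1 makes at most $K$ Newton steps. It either outputs $g\in\mathcal B$ with $\|\mu(g\cdot X)\|^2<\varepsilon$, or correctly reports that $X$ is not admissible. It uses $\mathrm{poly}(n)\cdot\widetilde O(b/\sqrt\varepsilon)$ bit operations for the uniform target, and $\mathrm{poly}(n,b)\cdot\widetilde O(1/\sqrt\varepsilon)$ for a target with $b$-bit rational entries.*

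Together with Fact 2.1, this proves Theorem 1.1. Applying it to the tensor $A\cdot X$ of Lemma 2.3, whose entries have $\mathrm{poly}(n,b)$ bits, proves Theorem 1.2.

### 3.2 Analysis sketch

Our potential function adds the error to a multiple of the objective:
$$\Psi(g)=\|\mu(g\cdot X)\|+48N\,f_X(g).$$
The analysis has three steps.

1. Initially $\Psi=O(N(b+\log n))$. If $X$ is admissible, then $\Psi\ge-96N\ln n$ always.
2. A Newton step lowers $\Psi$ by at least $\|\mu\|/2$. The guaranteed progress of a first-order step is only proportional to $\|\mu\|^2$.
3. Every step has condition number at most 2. So $2^j$ consecutive steps can be chosen knowing only the leading $s+O(2^j)$ bits of the current tensor.

The first two steps bound the number of iterations, and the third bounds their total cost.

### 3.3 Progress in one step

For $T\in\mathcal B$ put
$$\Theta(Y,T)=\|\mu(T\cdot Y)\|-\|\mu(Y)\|+48N\Big(\ln\frac{\|T\cdot Y\|^2}{\|Y\|^2}-\chi(T)\Big).$$
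Then $\Psi(Tg)-\Psi(g)=\Theta(g\cdot X,T)$.

**Proposition 3.2.** *The Newton step (2) satisfies $\|Z\|\le1/(8N)$ and $\Theta(Y,T)\le-\|\mu(Y)\|/2$.*

*Proof.* Normalize $\|Y\|=1$ and write $\mu=\mu(Y)$.

*A weighted family of vectors.* We absorb the target by the usual shifting device. Form a family of unit vectors $v_j$ with weights $c_j>0$. It contains $Y$ with weight 1. For each pair $(i,r)$ with $p_{i,r}>p_{i,r+1}$, it also contains
$$e_{r+1}\wedge\dots\wedge e_{n_i}\in\textstyle\bigwedge^{n_i-r}\mathbb R^{n_i}\qquad\text{with weight }p_{i,r}-p_{i,r+1}.$$
For the uniform target, the family consists of $Y$ alone.

On each of these spaces, write $\hat W$ for the Lie algebra action of $W$. For $W\in\mathfrak s$ it is a symmetric operator of norm at most $N\|W\|$. On an exterior power, this holds because the trace norm of $W_i$ is at most $\sqrt{n_i}\|W_i\|_F$. For a vector $u$ in one of the spaces, define $\nu(u)\in\mathfrak s$ by $\langle\nu(u),W\rangle=\langle u,\hat Wu\rangle$. Then $\|\nu(u)\|\le N\|u\|^2$.

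For the wedge $v$ indexed by $(i,r)$, the component of $\hat Wv$ along $v$ is $\sum_{a>r}(W_i)_{aa}$. The remaining coordinates of $\hat Wv$ are, up to sign, the entries $(W_i)_{aa'}$ with $a\le r<a'$. Moreover, any $T\in\mathcal B$ multiplies $v$ by $\prod_{a>r}(T_i)_{aa}$. Summing over $r$, and using $\operatorname{tr}W_i=0$ and $\det T_i=1$, gives
$$\mu(T\cdot Y)=\sum_jc_j\frac{\nu(Tv_j)}{\|Tv_j\|^2},\qquad \ln\|T\cdot Y\|^2-\chi(T)=\sum_jc_j\ln\|Tv_j\|^2.\tag{4}$$
In the same way, with $A_j=\hat Z-\langle v_j,\hat Zv_j\rangle I$ on the space of $v_j$, definition (1) becomes
$$\langle HZ,W\rangle=\sum_jc_j\langle A_jv_j,\hat Wv_j\rangle .\tag{5}$$

Put
$$Q=\langle HZ,Z\rangle=\sum_jc_j\|A_jv_j\|^2,\qquad \Lambda=Q+\lambda\|Z\|^2=-\langle\mu,Z\rangle .$$
Since $\Lambda\le\|\mu\|\|Z\|$, we obtain
$$\lambda\|Z\|\le\|\mu\|,\qquad\|Z\|\le\frac1{8N},\qquad NQ\le\frac{\|\mu\|}8,\qquad\|A_j\|_{\rm op}\le\frac14 .\tag{6}$$

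The tuple $Te^{-Z/2}$ consists of rotations. These preserve norms and act on $\nu$ by conjugation. We may therefore replace $T$ by $e^{Z/2}$ on the right-hand sides of (4), as long as we only use the norm of the first one.

*The objective.* Let $u_j(t)=e^{tA_j/2}v_j$ for $0\le t\le1$. By (6),
$$\|A_ju_j(t)\|^2\le e^{1/4}\|A_jv_j\|^2\le\tfrac43\|A_jv_j\|^2.$$
The function $\|u_j(t)\|^2$ has derivative zero at $t=0$ and second derivative $\|A_ju_j(t)\|^2$. Hence
$$1\le\|u_j(1)\|^2\le1+\tfrac23\|A_jv_j\|^2.\tag{7}$$
By (4),
$$\ln\|T\cdot Y\|^2-\chi(T)=\langle\mu,Z\rangle+\sum_jc_j\ln\|u_j(1)\|^2\le-\Lambda+\tfrac23Q\le-\tfrac13\Lambda.\tag{8}$$

*The marginals.* Let $\phi(t)=\sum_jc_j\nu(u_j(t))$. Then $\phi(0)=\mu$, and (5) gives $\phi'(0)=HZ=-\mu-\lambda Z$. For the second derivative we use the identity
$$A^2\hat W+2A\hat WA+\hat WA^2=4A\hat WA+[A,[A,\hat W]].$$
For $A=A_j$, the last term is the action of $[Z,[Z,W]]$. This element of $\mathfrak s$ does not depend on $j$ and has norm at most $4\|Z\|^2\|W\|$. Therefore
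$$\langle\phi''(t),W\rangle=\sum_jc_j\langle A_ju_j(t),\hat WA_ju_j(t)\rangle+\tfrac14\big\langle\phi(t),[Z,[Z,W]]\big\rangle .$$
With $M=\max_{0\le t\le1}\|\phi(t)\|$, this gives $\|\phi''(t)\|\le\frac43NQ+\|Z\|^2M$. By Taylor's theorem,
$$\big\|\phi(t)-\big((1-t)\mu-t\lambda Z\big)\big\|\le\tfrac23NQ+\tfrac12\|Z\|^2M.\tag{9}$$
From (6) and (9) we get $M\le\frac{13}{12}\|\mu\|+\frac1{128}M$, so $M\le2\|\mu\|$. Taking $t=1$ in (9) now gives
$$\|\phi(1)\|\le\lambda\|Z\|+\tfrac23NQ+\tfrac1{64}\|\mu\|.$$

By (7), normalizing the vectors $u_j(1)$ changes $\phi(1)$ by at most $\sum_jc_jN(\|u_j(1)\|^2-1)\le\frac23NQ$. By the AM–GM inequality,
$$\lambda\|Z\|\le\tfrac14\|\mu\|+\frac{\lambda^2\|Z\|^2}{\|\mu\|}\le\tfrac14\|\mu\|+16N\lambda\|Z\|^2 .$$
Combining these bounds with (4) yields
$$\|\mu(T\cdot Y)\|\le\tfrac12\|\mu\|+16N\Lambda .$$
Adding $48N$ times (8) cancels the term in $\Lambda$ and proves the proposition. ∎

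The progress survives small errors in both the tensor and the step.

**Lemma 3.3.** *There is an absolute constant $c>0$ with the following property. Let $0<\delta\le1$, $\eta\le c\delta/(Nd)$ and $\mathrm{dist}(Y,\tilde Y)\le\eta$.*

1. *We have $\|\mu(Y)-\mu(\tilde Y)\|<\delta$.*
2. *Suppose that $\|\mu(\tilde Y)\|>\delta$, that $T$ is the Newton step at $\tilde Y$, and that $\tilde T\in\mathcal B$ satisfies $\|\tilde T_i-T_i\|_F\le\eta$ for all $i$. Then $\kappa(\tilde T)\le2$ and $\Theta(Y,\tilde T)\le-\delta/4$.*

*Proof.* Normalize both tensors. On tensors with norm in $[\frac12,2]$, each marginal and the logarithm of the norm are $O(1)$-Lipschitz. So $\mu$ is $O(\sqrt d)$-Lipschitz there, which gives the first claim.

By Proposition 3.2, $\sum_i\|Z_i\|_{\rm op}\le1/8$. Thus the singular values of $T$ on $V$ lie in $[e^{-1/16},e^{1/16}]$, and so do the diagonal entries of each $T_i$. Replacing the factors one at a time gives $\|\tilde T-T\|_{\rm op}=O(d\eta)$ on $V$. For small $c$ this implies $\kappa(\tilde T)\le2$.

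We also have $\|\tilde T\cdot Y-T\cdot\tilde Y\|=O(d\eta)$ and $|\chi(\tilde T)-\chi(T)|=O(d\eta)$. Hence
$$\Theta(Y,\tilde T)\le\Theta(\tilde Y,T)+O(Nd\eta)\le-\delta/2+O(c\delta).\qquad∎$$

### 3.4 Analysis of the algorithm

*Proof of Theorem 3.1.* Let $g^{(t)}=\tilde T^{(t)}\cdots\tilde T^{(1)}$ and $Y^{(t)}=g^{(t)}\cdot X$. The tensors $Y^{(t)}$ serve only the analysis. We claim that whenever $\mathrm{Run}(j,\tilde Y)$ is entered after $t$ recorded steps,
$$\mathrm{dist}(\tilde Y,Y^{(t)})\le2^{-s_j}.\tag{10}$$

We use induction along the execution. The claim holds for the first call. In any call satisfying (10), the distance after rounding is at most $2^{1-s_j}$.

If $j=0$, this is at most $\eta$. So Lemma 3.3 applies, and a recorded step has condition number at most 2.

If $j>0$, the first recursive call satisfies (10), because $s_j-1\ge s_{j-1}$. If it returns, it returns a product $g$ of $2^{j-1}$ steps, so $\kappa(g)\le2^{2^{j-1}}$. By (3), the argument of the second call is within distance $2^{2+2^{j-1}-s_j}$ of the current exact tensor. This is at most $2^{-s_{j-1}}$, since $s_j-s_{j-1}=2^{j+1}\ge2+2^{j-1}$. The claim follows.

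If the algorithm reaches **Finish** after $t$ steps, Lemma 3.3 gives $\|\mu(Y^{(t)})\|<2\delta\le\sqrt\varepsilon$, as required. Otherwise it makes $K$ steps, and each lowers $\Psi$ by at least $\delta/4$. Since $\|X\|^2\le n4^b$, we have $\Psi(I)\le2N+48N\ln(n4^b)$. If $X$ were admissible, we would obtain
$$K\delta/4\le N(2+144\ln n+96b\ln2)<100N(b+\log_2n).$$
This contradicts the choice of $K$.

**Bit complexity.** Note that $s=O(\log(n/\varepsilon))$. At level 0, the rounded tensor has entries of $O(s)$ bits, and $Z$ is found by solving a rational linear system of dimension at most $\sum_{i\geq1}n_i^2$.

The eigenvalues of $e^{Z_i}$ lie in $[e^{-1/8},e^{1/8}]$, so its principal minors lie in $[e^{-n_i/8},e^{n_i/8}]$. The exponential series and the Cholesky formulas in terms of minors therefore give $T_i$ to accuracy $\eta/\mathrm{poly}(n)$, using $\mathrm{poly}(n,s)$ bit operations. Round this approximation to a dyadic triangular matrix with $O(s)$-bit entries. Then replace its last diagonal entry by the reciprocal of the product of the other diagonal entries.

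The result $\tilde T_i$ has determinant exactly one and is within $\eta$ of $T_i$. It is an integer matrix divided by one integer, all of $O(ns)$ bits. Thus a step costs $\mathrm{poly}(n,s)$ for the uniform target and $\mathrm{poly}(n,s,b)$ in general.

We keep all products in this form, without reducing fractions. A product of $2^j$ steps has numbers of $O(2^jns)$ bits. Apart from its recursive calls and the step computation just described, a call at level $j$ performs $\mathrm{poly}(n)$ arithmetic operations on integers of $2^js\cdot\mathrm{poly}(n)$ bits. This includes the root call, because $b\le K$.

There are at most $K/2^j$ calls at level $j$. With fast integer multiplication and division, each of the $k+1$ levels costs $\mathrm{poly}(n)\cdot\widetilde O(K)$. The same bound covers **Finish**. Substituting $K=O(N(b+\log n)/\sqrt\varepsilon)$ completes the proof. ∎

## 4 Arithmetic circuits and the null cone

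In this section we construct a tensor that lies in the null cone exactly when a given computation outputs zero.

### 4.1 The tensor of a program

A *bilinear program* of length $m$ consists of the following data, all with integer coefficients:

- spaces $V_1,\dots,V_m$, each equal to $\mathbb C$ or $\mathbb C^2$;
- a vector $x_1\in V_1$;
- for $2\le c\le m$, a bilinear map $\beta_c:V_{l(c)}\times V_{r(c)}\to V_c$, where $l(c),r(c)<c$;
- a linear form $\omega$ on $V_m$.

The program computes $x_c=\beta_c(x_{l(c)},x_{r(c)})$, and its *value* is $\omega(x_m)$. We require that all $x_c$ are nonzero.

Introduce further copies $C_0,\dots,C_m$ and $O$ of $\mathbb C$, with basis vectors $t_0,\dots,t_m$ and $o$. We call $V_1,\dots,V_m,C_1,\dots,C_m$ the *wires*. Let $W$ be their direct sum and $w=\dim W$. Introduce also $w+1$ *fillers* $F_j=\mathbb Cf_j$. Put
$$U_1=U_2=W\oplus C_0\oplus F_1\oplus\dots\oplus F_{w+1},\qquad U_3=W\oplus O .$$
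Thus $n_1=n_2=2w+2$ and $n_3=w+1$. We call the wires, the fillers, $C_0$ and $O$ *blocks*.

The tensor $X$ is a list of *slices*, indexed by its 0-th factor. Each slice is a bilinear map $U_1\times U_2\to U_3$. It projects its two arguments onto one block each and then applies one of the following maps.

1. **Copy slices.** For every wire $E$ and filler $F$, the scalar multiplications $E\times F\to E$ and $F\times E\to E$.
2. **Source slices.** For every pair of fillers $F_j,F_{j'}$, the map $(f_j,f_{j'})\mapsto x_1$ and the map $(f_j,f_{j'})\mapsto o$.
3. **Gate slices.** The maps $\beta_c$, and the maps $(t_{j-1},t_{j-1})\mapsto t_j$ for $1\le j\le m$.
4. **The output slice.** The map $C_m\times V_m\to O$ given by $(t_m,x)\mapsto\omega(x)\,o$.

There are $n_0=O(m^2)$ slices, so $n=O(m^5)$.

The copy slices tie together the three occurrences of each wire. The chain $C_0,\dots,C_m$ squares repeatedly, which offsets the exponential degree of the program.

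**Proposition 4.1.** *The tensor $X$ is in the null cone if and only if the value of the program is zero.*

### 4.2 Proof of Proposition 4.1

Let a triple $h=(h_1,h_2,h_3)$ of invertible matrices act on slices by
$$(h\cdot S)(x,y)=h_3S(h_1^{-1}x,h_2^{-1}y).$$
This is the usual action of $g=(h_1^{-\mathsf T},h_2^{-\mathsf T},h_3)$. Put
$$\Phi(h)=2\ln|\det h_3|-\ln|\det h_1|-\ln|\det h_2| .$$
Rescaling the three matrices to determinant one multiplies $\|h\cdot X\|$ by $e^{-\Phi(h)/(2w+2)}$. So $X$ is in the null cone exactly when $\Phi$ is unbounded above on the set $\{h:\|h\cdot X\|\le1\}$.

**Value zero.** Let $0<\theta<1$. We choose block diagonal $h_1,h_2,h_3$ that agree on the blocks they share:

- They are the identity on the fillers and on $O$.
- They multiply $C_j$ by $\theta^{2^j}$.
- On $V_c$, they send $x_c$ to $e_1$. If $\dim V_c=2$, they send a fixed complementary vector $x_c'$ to $\theta^{-2^m}e_2$.

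The wires contribute nothing to $\Phi$, so $\Phi(h)=-2\ln\theta$. This tends to infinity as $\theta\to0$. It remains to check that all slices of $h\cdot X$ stay bounded.

The copy slices, the source slices and the gates between the $C_j$ do not depend on $\theta$. The transformed gate $\beta_c$ sends $(e_1,e_1)$ to $e_1$. On any other pair of basis vectors, the arguments contribute at least one factor $\theta^{2^m}$, and $h_3$ contributes at most $O(\theta^{-2^m})$. The transformed output slice has entries $\theta^{-2^m}\omega(x_m)=0$ and, if $\dim V_m=2$, $\omega(x_m')$.

Dividing $h_3$ by a constant now gives $\|h\cdot X\|\le1$. Hence $X$ is in the null cone.

**Nonzero value.** Suppose that $\|h\cdot X\|\le1$. We show that $\Phi(h)\le0$.

Each slice is supported on a single triple of blocks. Its norm after applying $g$ therefore depends only on the diagonal blocks of the matrices $g_i^\dagger g_i$. By Fischer's inequality, deleting the off-diagonal blocks of a positive definite matrix does not decrease its determinant. We may thus assume that $g$, and hence $h$, is block diagonal.

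Write $|x|_i=\|h_ix\|$. Every slice $S$ satisfies
$$|S(x,y)|_3\le|x|_1\,|y|_2 .\tag{11}$$
For $a,a'>0$, replacing $h$ by $(ah_1,a'h_2,aa'h_3)$ changes neither $h\cdot X$ nor $\Phi(h)$. So we may assume that $\min_j|f_j|_1=\min_j|f_j|_2=1$.

Applied to the source slices, (11) gives $|x_1|_3\le1$ and $|o|_3\le1$. Applied to the copy slices, it gives $|x|_3\le|x|_i$ for $i=1,2$ and all $x$ in a wire $E$. Thus all singular values of $h_3h_i^{-1}$ on $E$ are at most one. Write their product as $e^{-\sigma_i(E)}$. Then $\sigma_i(E)\ge0$, and the smallest singular value is at least $e^{-\sigma_i(E)}$, so
$$|x|_i\le e^{\sigma_i(E)}|x|_3\qquad(x\in E).\tag{12}$$

Let $\sigma_C$ be the sum of $\sigma_1+\sigma_2$ over the wires $C_j$, and let $\sigma_V$ be the same sum over the wires $V_c$. Put $\tau=\ln|t_0|_1+\ln|t_0|_2$. The fillers contribute a nonpositive amount to $\Phi$, so
$$\Phi(h)\le2\ln|o|_3-\tau-\sigma_C-\sigma_V.\tag{13}$$

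Now apply (11) and (12) to the gates. Along the chain,
$$\ln|t_1|_3\le\tau,\qquad\ln|t_{j+1}|_3\le2\ln|t_j|_3+\sigma_1(C_j)+\sigma_2(C_j).$$
With one more use of (12), this gives $\ln|t_m|_1\le2^{m-1}(\tau+\sigma_C)$. Along the program,
$$\ln|x_c|_3\le\ln|x_{l(c)}|_3+\ln|x_{r(c)}|_3+\sigma_V .$$
By induction $\ln|x_c|_3\le(2^{c-1}-1)\sigma_V$, and so $\ln|x_m|_2\le2^{m-1}\sigma_V$.

The value is a nonzero integer, so the output slice gives
$$\ln|o|_3\le\ln|t_m|_1+\ln|x_m|_2\le2^{m-1}(\tau+\sigma_C+\sigma_V).$$
Since $\ln|o|_3\le0$, we conclude that
$$2\ln|o|_3\le2^{1-m}\ln|o|_3\le\tau+\sigma_C+\sigma_V.$$
By (13), $\Phi(h)\le0$. ∎

### 4.3 Identity testing

*Proof of Theorem 1.4.* The problem EquSLP is the following. We are given a program $z_1=1$, $z_c=z_{l(c)}\circ_c z_{r(c)}$ with $\circ_c\in\{+,-,\times\}$, and we must decide whether the integer $z_m$ is zero. ACIT has a polynomial-time many-one reduction to EquSLP [ABKM09, Section 2].

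Take $V_c=\mathbb C^2$, $x_1=(1,1)$ and $\omega(u)=u_2$. For the three operations use
$$\beta_\times(u,v)=(u_1v_1,\;u_2v_2),\qquad\beta_\pm(u,v)=(u_1v_1,\;u_2v_1\pm u_1v_2).$$
Then $x_c=(1,z_c)\ne0$, and the value is $z_m$. The tensor $X$ has entries in $\{0,\pm1\}$ and can be written down in polynomial time. Proposition 4.1 completes the proof. ∎

**Corollary 4.2.** *Suppose that one of the following holds for $d=3$.*

1. *Null-cone membership is in NP.*
2. *A deterministic algorithm distinguishes $\inf_g\mathrm{ds}(g\cdot X)=0$ from $\inf_g\mathrm{ds}(g\cdot X)\ge\varepsilon$ in time $\mathrm{poly}(n,b,\log(1/\varepsilon))$.*

*Then $\mathrm{NEXP}\not\subseteq\mathrm{P/poly}$, or the permanent has no arithmetic circuits of polynomial size.*

*Proof.* Nonzero tensors in the null cone satisfy $\mathrm{ds}\ge\exp(-O(n\log n))$ [BGOWW17, Lemma 4.9]. So the second hypothesis puts null-cone membership in P and implies the first. By Theorem 1.4, the first puts ACIT in NP. Kabanets and Impagliazzo [KI04] proved that the stated conclusion holds whenever ACIT is in nondeterministic subexponential time. ∎

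## 5 The size of approximate scalings

We now prove Theorem 1.3. Approximate balance will force mass through every gate of a repeated squaring program, and this in turn will force one slice to be very small.

**The instance.** Take the program with $V_c=\mathbb Cv_c$, $x_1=v_1$, $\beta_c(v_{c-1},v_{c-1})=v_c$ and $\omega(v_m)=1$. Here $w=2m$. The value is 1, so the tensor of this program is not in the null cone.

Add one *witness slice* $(f_1,v_m)\mapsto o$. Then multiply every slice by $2^b$, except the source slices into $V_1$. The resulting tensor $X$ has entries in $\{0,1,2^b\}$. It is still outside the null cone, because a sequence in $G$ that sends $X$ to zero sends each slice to zero.

For the analysis we divide $X$ by $2^b$. Each slice $S$ then has a single nonzero entry $a_S$. It equals $2^{-b}$ for the source slices into $V_1$, and $1$ for all other slices.

**Masses.** Let $Y=g\cdot X$ satisfy $\mathrm{ds}(Y)\le\varepsilon$, and put $\eta=(2w+2)\sqrt\varepsilon=2^{-m}/12$. Define the *mass* of a slice by
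$$\varphi_S=(2w+2)\,\|g\cdot S\|^2/\|Y\|^2 .$$
The *load* of a basis vector $u$ in factor $i$ is the total mass of the slices whose nonzero entry has $i$-th index $u$.

All slices have rank one. Hence $(2w+2)\rho_i(Y)=MM^\dagger$, where column $u$ of the square matrix $M$ is $g_iu/\|g_iu\|$ times the square root of the load of $u$. The loads are the diagonal entries of $M^\dagger M$, which has the same spectrum as $MM^\dagger$. So every load is within $\eta$ of 1 in factors 1 and 2, and within $\eta$ of 2 in factor 3. In particular, every mass is at most 2.

For a wire $E$, let $\mathrm{in}(E)$ be the mass of the non-copy slices with target $E$. Let $\mathrm{out}(E)$ be the mass of the non-copy slices with an argument in $E$, counted once for each such argument. Subtract the loads of $E$ in factors 1 and 2 from its load in factor 3. The copy slices cancel, and we obtain
$$|\mathrm{in}(E)-\mathrm{out}(E)|\le3\eta.\tag{14}$$

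Put $\alpha_j=\mathrm{in}(C_j)$ and $\gamma_j=\mathrm{in}(V_j)$. Only one slice involves $t_0$, so $\alpha_1\ge1-\eta$. For $j<m$ we have $\mathrm{out}(C_j)=2\alpha_{j+1}$, and (14) gives
$$\alpha_{j+1}+3\eta\ge\tfrac12(\alpha_j+3\eta).$$
Hence $\alpha_m\ge2^{1-m}-3\eta$. By (14) for $C_m$, the output slice has mass at least $2^{1-m}-6\eta$. By (14) for $V_m$,
$$\gamma_m\ge2^{1-m}-9\eta=2^{-m}+3\eta .$$
For $j<m$ we have $\mathrm{out}(V_j)=2\gamma_{j+1}$, so $\gamma_j-3\eta\ge2(\gamma_{j+1}-3\eta)$. It follows that
$$\gamma_j\ge2^{-j}\qquad(1\le j\le m).\tag{15}$$

**The witness slice.** Define
$$q_1(u)=\|g_1u\|^{-2},\qquad q_2(u)=\|g_2u\|^{-2},\qquad q_3(u)=(2w+2)\|g_3u\|^2/\|Y\|^2 .$$
A slice with indices $(u_1,u_2,u_3)$ has mass
$$\varphi_S=a_S^2\,\frac{q_3(u_3)}{q_1(u_1)\,q_2(u_2)} .$$
This formula is unchanged if we multiply $q_1,q_2,q_3$ by $a,a',aa'$ respectively. So we may assume that $\min_jq_1(f_j)=\min_jq_2(f_j)=1$.

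Since all masses are at most 2, the copy slices and the source slices into $O$ give
$$q_1(v_j),\,q_2(v_j)\ge\tfrac12q_3(v_j),\qquad q_3(o)\le2 .$$
By (15), the source slices into $V_1$ and the gate slices give
$$\tfrac12\le\gamma_1\le(2m+1)^2\,4^{-b}q_3(v_1),\qquad q_3(v_{j+1})=\gamma_{j+1}q_1(v_j)q_2(v_j)\ge2^{-j-3}q_3(v_j)^2 .$$
Put $L_j=\log_2q_3(v_j)-j-4$. These inequalities say that
$$L_1\ge2b-2\log_2(2m+1)-6\ge b,\qquad L_{j+1}\ge2L_j .$$
So $L_m\ge b2^{m-1}$, and the mass of the witness slice is
$$\frac{q_3(o)}{q_1(f_1)\,q_2(v_m)}\le\frac4{q_3(v_m)}\le2^{-b2^{m-1}} .$$

This slice of $Y$ is nonzero, because $g$ is invertible. Thus $Y$ has a nonzero entry of absolute value at most $2^{-b2^{m-2}}\|Y\|$. It also has an entry of absolute value at least $\|Y\|/\sqrt n$. This proves the bound on the ratio.

Finally, consider two nonzero complex numbers whose real and imaginary parts are fractions of $L$-bit integers. The ratio of their absolute values is at most $2^{2L+1}$. So $Y$ needs $L=\Omega(b2^m)$. Every entry of $Y$ is an entry of $X$ times a product of three entries of $g$, so $g$ also needs $L=\Omega(b2^m)$. Since $2^m=\Omega\big(1/(\sqrt\varepsilon\log(1/\varepsilon))\big)$, Theorem 1.3 follows. ∎

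## 6 Conclusion and open problems

For output written in binary, the cost of tensor scaling is $b/\sqrt\varepsilon$, up to logarithms and a polynomial in $n$. Our algorithm does not decide null-cone membership in polynomial time, and Theorem 1.4 shows that doing so deterministically would derandomize identity testing. The following questions remain.

1. Is null-cone membership in BPP? Neither of our lower bounds rules this out.
2. Can one find a scaling, represented by an arithmetic circuit, using $\mathrm{poly}(n,b,\log(1/\varepsilon))$ arithmetic operations?
3. Our hard instances have $n_0>1$. Do Theorems 1.3 and 1.4 hold for $d=3$ and $n_0=1$?
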